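# GEODESIC SPHERICAL MAXIMAL OPERATORS BEYOND CONJUGATE POINTS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$, and let $\sigma_x$ be the normalized measure on the unit sphere $S_xM\subset T_xM$. The geodesic spherical means and their maximal function are

$$A_tf(x)=\int_{S_xM}f(\exp_x tv)\,d\sigma_x(v),\qquad \mathcal M_Tf(x)=\sup_{0<t\le T}|A_tf(x)|.$$

In Euclidean space the maximal operator is bounded on $L^p$ exactly when $p>d/(d-1)$, by the theorems of Stein [15] for $d\ge3$ and Bourgain [3] for $d=2$. The work of Sogge and Stein [13] and of Sogge [11] gives the same range on $M$ when $T$ is smaller than the injectivity radius; see also [12]. These proofs treat $A_t$ as a Fourier integral operator associated with a pair of canonical graphs, and they apply up to the first conjugate point. After that point geodesic spheres may develop cusps or collapse to sets of lower dimension.

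Spherical means of a fixed radius were studied by Tsujishita [18] and Sunada [17]. The effect of particular types of caustics has been analyzed for the wave group by Comech [5] and for the X-ray transform by Stefanov and Uhlmann [14]. To our knowledge it has remained open whether the spherical maximal theorem continues to hold past conjugate points.

We answer this question in every dimension. The answer depends on the regularity of the metric. For analytic metrics there is a maximal theorem with no assumption on the caustics.

**Theorem 1.1.** *Let $M$ be a closed real analytic Riemannian manifold of dimension $d\ge2$, and let $T<\infty$. Then for $2<p\le\infty$*

$$\|\mathcal M_Tf\|_{L^p(M)}\le C\|f\|_{L^p(M)}.$$

The exponent $2$ cannot be lowered, however large the dimension.

**Theorem 1.2.** *Let $d\ge2$ and give $(\mathbb R/2\pi\mathbb Z)^d$ the analytic metric*

$$(2+\cos y_d)^2(dy_1^2+\dots+dy_{d-1}^2)+dy_d^2 .$$

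*There is a nonnegative $f\in L^2$ such that $\mathcal M_8f=\infty$ on a nonempty open set.*

For metrics which are merely smooth there is in general no maximal theorem at all.

**Theorem 1.3.** *Every closed manifold of dimension $d\ge2$ carries a $C^\infty$ metric for which $\mathcal M_4$ is not of restricted weak type $(p,p)$ for any $p<\infty$. On $S^d$ such metrics exist in every $C^\infty$ neighborhood of the round metric.*

*Remarks.* (i) We prove Theorem 1.1 for smooth $f$. The usual limiting argument extends it to $L^p$. It also shows that, for $f\in L^p$ with $p>2$ and almost every $x$, the function $t\mapsto A_tf(x)$ is defined and continuous on $[0,\infty)$.

(ii) Analyticity enters only through (2.2) below. That condition also holds for a smooth metric if, for $0<t\le T$, the Jacobian of $\exp_x$ at $tv$ never vanishes to infinite order as a function of $v\in S_xM$.

(iii) For every smooth metric, Proposition 3.2 shows that $\mathcal M_T$ maps the Sobolev space $L^p_s$ to $L^p$ when $2<p<\infty$ and $s>0$. Thus an arbitrarily small amount of smoothness removes the failure in Theorem 1.3.

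To prove Theorem 1.1 we regard $A_tf$ as a velocity average for the geodesic flow. Estimates for such averages are insensitive to conjugate points, and they bound each dyadic frequency uniformly. We then split the frequencies at the reciprocal of the distance from $t$ to the nearest conjugate time. The low frequencies are controlled by a maximal function evaluated at conjugate points, and analyticity gives geometric decay for the rest.

Section 2 contains facts about Jacobi fields and the proofs of Theorems 1.2 and 1.3. Theorem 1.1 is proved for $d\ge3$ in §§3–4. The additional estimate needed for $d=2$ is in §5, where we use a theorem of Bentsen [2].

We write $z=(x,v)$ for points of the unit sphere bundle $SM$, and $\pi$ for the projection to $M$. The geodesic flow is $\Phi_t$, its generator is $X$, and $\gamma_z(t)=\pi\Phi_tz$. The flow preserves $dz=d\sigma_x(v)\,dx$. We assume $T\ge1$ and set

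$$\|u\|_{p,*}=\Big\|\sup_{t\in\mathbb Q\cap[0,T]}|u(t,\cdot)|\Big\|_{L^p(M)} .$$

Implicit constants and the small positive exponents $c,\epsilon$ may depend on $M$, $T$ and $p$, and may change from line to line.

## 2. Preliminaries

Define a linear map $B(z,t)$ of $T_xM$ as follows. Set $Bv=v$. For $w\perp v$, take the Jacobi field along $\gamma_z$ with initial data $(0,w)$, and let $Bw$ be its value at time $t$, parallel transported back to $x$. Let $J=\det B$, let $B^\sharp$ be the adjugate of $B$, and let $b$ be the least singular value of $B$. Put

$$\mathcal C(z)=\{t\in\mathbb R:J(z,t)=0\},\qquad \delta(z,t)=\operatorname{dist}(t,\mathcal C(z)).$$

Note that $0\in\mathcal C(z)$. By the Morse–Schoenberg comparison theorem, the cardinality of $\mathcal C(z)\cap[-4T,4T]$ is bounded independently of $z$.

**Lemma 2.1.** *For $|t|\le3T$ we have $\delta(z,t)\approx b(z,t)\approx\delta(\Phi_tz,-t)$.*

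**Proof.** The function $b$ is Lipschitz in $t$ and vanishes on $\mathcal C(z)$, so $b\lesssim\delta$.

For the converse we use Green's argument [9]. On $(t-\delta,t+\delta)$ the symmetric map $B'B^{-1}$ of $v^\perp$ solves the Riccati equation. For a unit vector $w\perp v$, the function $u=\langle B'B^{-1}w,w\rangle$ therefore satisfies $u'\le\kappa^2-u^2$, where $\kappa^2>0$ bounds the curvature in absolute value. Since $u$ is finite on the whole interval, $|u(t)|\le\kappa\coth(\kappa\delta)\lesssim\delta^{-1}$. Hence

$$|w|\lesssim|Bw|+|B'w|\lesssim\delta^{-1}|Bw|.$$

Finally, the Wronskian of two Jacobi fields is constant. On the normal spaces this identifies $B(\Phi_tz,-t)$ with $-B(z,t)^*$, so $b(\Phi_tz,-t)=b(z,t)$. $\square$

**Lemma 2.2.** *For lower semicontinuous $H\ge0$ on $M$ let*

$$\mathcal NH(x)=\int_{S_xM}\ \sum_{t\in\mathcal C(x,v)\cap[0,2T]}H(\gamma_{x,v}(t))\,d\sigma_x(v).$$

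*Then $\|\mathcal NH\|_p\lesssim\|H\|_p$ for $1\le p\le\infty$.*

**Proof.** The sum has boundedly many terms, so by Hölder's inequality it suffices to take $p=1$. Lower semicontinuity and Fatou's lemma give

$$\|\mathcal NH\|_1\le\liminf_{r\to0}\frac1{2r}\int_{-3T}^{3T}\int_{SM}\mathbf 1_{\{\delta(z,t)<r\}}H(\pi\Phi_tz)\,dz\,dt .$$

Substitute $z'=\Phi_tz$. By Lemma 2.1 the integrand vanishes unless $\delta(z',-t)\lesssim r$. For fixed $z'$ this restricts $t$ to a set of measure $O(r)$. $\square$

The next lemma is a familiar consequence of the Noetherian property of analytic germs; compare [16].

**Lemma 2.3.** *Let $g(v,q)$ be real analytic for $v\in S^{d-1}$ and $q$ near a compact set $K\subset\mathbb R^m$. Then, uniformly for those $q\in K$ with $g_q=g(\cdot,q)\not\equiv0$ and for $0<\varepsilon<1$,*

$$\|g_q\|_{C^1}\lesssim\|g_q\|_\infty,\qquad \big|\{v:|g_q(v)|\le\varepsilon\|g_q\|_\infty\}\big|\lesssim\varepsilon^c. \tag{2.1}$$

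**Proof.** In coordinates near $(v_0,q_0)$ write $g=\sum a_\alpha(q)(v-v_0)^\alpha$. In the ring of analytic germs in $(v,q)$, the $a_\alpha$ generate an ideal $I$. It is already generated by those with $|\alpha|\le N$, for some $N$. Since $g\in I+\mathfrak m^k$ for every power of the maximal ideal $\mathfrak m$, Krull's intersection theorem gives $g\in I$. Thus

$$g=\sum_{|\alpha|\le N}a_\alpha(q)u_\alpha(v,q)$$

with $u_\alpha$ analytic near $(v_0,q_0)$.

For $q$ near $q_0$, the functions $g_q/\max_{|\alpha|\le N}|a_\alpha(q)|$ are therefore uniformly bounded on a complex polydisc about $v_0$. Each has a Taylor coefficient of modulus one and order at most $N$. By Montel's theorem their suprema over the real points of the polydisc are bounded below. Hence $\max_{|\alpha|\le N}|a_\alpha(q)|\lesssim\|g_q\|_\infty$.

By compactness, the functions $g_q/\|g_q\|_\infty$ are uniformly bounded on a fixed complex neighborhood of $S^{d-1}$. Their closure in $C^\infty$ is compact and consists of nonzero analytic functions. Since the sphere is connected, at every point some derivative of bounded order is bounded below, uniformly over this closure. The standard sublevel set estimate now gives (2.1). $\square$

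Suppose that the metric is analytic, and let $\|\cdot\|_\infty$ denote the supremum in $v$. For $0\le t\le T$ define

$$\beta(t,x)=\frac{\|J(x,\cdot,t)\|_\infty}{\|B^\sharp(x,\cdot,t)\|_\infty},$$

with $\beta=0$ if $J(x,\cdot,t)\equiv0$. Since $BB^\sharp=J\cdot\mathrm{Id}$, we have $\beta\lesssim1$. Apply Lemma 2.3 to $J$ and to the entries of $B^\sharp$ in local analytic orthonormal frames. We find that, uniformly on $\{\beta>0\}$,

$$J(x,\cdot,t)\text{ and }B^\sharp(x,\cdot,t)\text{ satisfy (2.1).}\tag{2.2}$$

Where $J\ne0$ we have $b=|J|/|B^\sharp|$, with $|B^\sharp|$ the operator norm. Lemma 2.1 therefore yields

**Corollary 2.4.** *If $\beta=\beta(t,x)>0$ and $0<\varepsilon<1$, then*

$$\sigma_x\{v:\delta(x,v,t)\le\varepsilon\beta\}+\sigma_x\{v:\delta(x,v,t)\ge\beta/\varepsilon\}\lesssim\varepsilon^c .$$

**Counterexamples.** In the first example a cuspidal edge of the sphere lies in a fixed hypersurface, for an open set of centers.

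**Proof of Theorem 1.2.** Let $q(s)=2+\cos s$. The last coordinate $Y$ of $\gamma_{x,v}(t)$, lifted to $\mathbb R$, depends only on $r=x_d$, $w=v_d$ and $t$. It solves

$$Y_{tt}=(1-w^2)q(r)^2\frac{q'(Y)}{q(Y)^3},\qquad Y|_{t=0}=r,\quad Y_t|_{t=0}=w.$$

It is analytic in $(r,w,t)$ and satisfies

$$Y_t^2+(1-w^2)\frac{q(r)^2}{q(Y)^2}=1.\tag{2.3}$$

Take $r=0$. Then $Y(0,0,t)=0$, $Y_w(0,0,t)=\sqrt3\sin(t/\sqrt3)$ and $Y(0,1,t)=t$. Since $\sin(7/\sqrt3)<0$, the function $Y(0,\cdot,7)$ has a critical point in $(0,1)$. Differentiating (2.3) in $w$ shows that at this point

$$Y_tY_{tw}=w\,q(0)^2/q(Y)^2\ne0.$$

So the nearby zeros of $Y_w(0,\cdot,\cdot)$ form a curve $t=t(w)$, along which $Y_{ww}=-Y_{tw}\,t'(w)$. If $t(w)$ were constant, then $Y(0,\cdot,7)$ would be constant by analyticity, which is false. Hence there are $w_0\in(0,1)$ and $t_0\in(0,8)$ at which $Y_w=0$ and $Y_tY_{ww}\ne0$.

Let $s_0=Y(0,w_0,t_0)$. By the implicit function theorem, for every small $r$ the equations $Y=s_0$, $Y_w=0$ have a solution $(w_r,t_r)$ near $(w_0,t_0)$. Set

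$$f(y)=|y_d-s_0|^{-1/2}\Big(\log\frac1{|y_d-s_0|}\Big)^{-1}$$

where $|y_d-s_0|<1/10$ modulo $2\pi$, and $f=0$ elsewhere. Then $f\in L^2$. We have $|Y(r,w,t_r)-s_0|\lesssim(w-w_r)^2$, and the distribution of $v_d$ has a positive continuous density on $(-1,1)$. Thus for $x_d=r$

$$A_{t_r}f(x)\gtrsim\int_0^{c}\frac{du}{u\log(1/u)}=\infty.\qquad\square$$

In the second example we perturb the round sphere so that different small sets of directions refocus at prescribed points.

**Proof of Theorem 1.3.** *Step 1. The effect of a perturbation.* Let $g_0$ be the round metric on $S^d\subset\mathbb R^{d+1}$. Fix a small ball of radius $r_0$ about $x_0$, and identify $T_{x_0}S^d$ with $\mathbb R^d$. Let $h$ be smooth and homogeneous of degree one on $\mathbb R^d\setminus\{0\}$. On the unit sphere $\nabla h(v)=h(v)v+\nabla_Sh(v)$, where $\nabla_S$ is the tangential gradient. Choose $\chi\in C_0^\infty(0,r_0)$ with integral one, and set

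$$\psi(\exp_{x_0}rv)=\chi(r)h(v),\qquad g_\varepsilon=e^{2\varepsilon\psi}g_0 .$$

Consider the $g_\varepsilon$-geodesic with initial data $(x_0,v)$. Write its $\varepsilon$-derivative at $\varepsilon=0$ as $a(r)\gamma'(r)+N(r)$, with $N\perp\gamma'$. Linearizing the geodesic equation gives

$$a'=-\chi(r)h(v),\qquad N''+N=\frac{\chi(r)}{\sin r}\nabla_Sh(v),$$

with zero initial data. Thus $a(\pi)=-h(v)$ and $N(\pi)=\nabla_Sh(v)$. Since $\gamma'(\pi)=-v$, the derivative at $r=\pi$ equals $\nabla h(v)$.

For the round metric, $\gamma_{x,v}(t)=x\cos t+v\sin t$. Identify the tangent spaces near $x_0$ by radial parallel transport. By Taylor's formula, the $g_\varepsilon$-geodesic from $\exp_{x_0}(\varepsilon\xi)$ in the direction $v$ is, at time $\pi+\varepsilon s$, at the point

$$-\exp_{x_0}\big(\varepsilon(\xi+sv-\nabla h(v))+O(\varepsilon^2)\big).\tag{2.4}$$

For fixed $h$ this is uniform in $v$ and in bounded $\xi,s$.

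*Step 2. The choice of $h$.* We use a Nikodym set [6]. This is a null set $Z\subset\mathbb R^2$ such that through every point $\zeta$ there is a line contained in $Z\cup\{\zeta\}$. Interchanging the axes if necessary, we may assume that this line has direction $(s,1)$, $|s|\le1$, for all $\zeta$ in a subset of $[0,1]^2$ of outer measure at least $1/2$.

Given $L\ge1$, take a bounded open set $O\supset Z\cap[-1,2]^2$ with $|O|<1/L$. Consider the points $\zeta$ for which some segment

$$\{\zeta+w(s,1):1/2\le w\le1\},\qquad |s|\le1,$$

lies in $O$. They form an open set of measure at least $1/2$. Take a compact subset $K$ with $|K|\ge1/4$. By compactness there is $0<\rho<1$ such that, for each $\zeta\in K$, the $\rho$-neighborhood of one such segment lies in $O$.

Let $\Lambda=4/\rho$, and let $2c_0$ be the normalized measure of $\{v\in S^{d-1}:v_1\ge1/2\}$. In this cap choose finitely many disjoint compact sets $V_i$ of diameter less than $\rho/(4\Lambda)$, whose union $V$ has measure at least $c_0$. Pick $v^i\in V_i$, and choose $h$ so that

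$$h(v)=-\Lambda v^i_1\,v_2\quad\text{near }V_i .$$

Then $|\nabla h(v)+\Lambda v_1e_2|<\rho/4$ on $V$. (This is the elementary step behind Alberti's theorem [1].) Define

$$K'=\{\xi:(\xi_1,\xi_2/\Lambda)\in K,\ |\xi_j|\le1\text{ for }j\ge3\},$$

$$O'=\{\eta:(\eta_1,\eta_2/\Lambda)\in O,\ |\eta_j|<3\text{ for }j\ge3\}.$$

For $\xi\in K'$ choose the $s$ that belongs to $(\xi_1,\xi_2/\Lambda)$. If $v\in V$ and $\eta=\xi+sv-\nabla h(v)$, then

$$\big|(\eta_1,\eta_2/\Lambda)-(\xi_1,\xi_2/\Lambda)-v_1(s,1)\big|\le\rho/2 .$$

So $\eta$ stays in a fixed compact subset of $O'$.

Let $E=-\exp_{x_0}(\varepsilon O')$. By (2.4), for all sufficiently small $\varepsilon$ we have $\mathcal M_4\mathbf 1_E\ge c_0$ on $\exp_{x_0}(\varepsilon K')$. Consequently

$$|\{\mathcal M_4\mathbf 1_E\ge c_0\}|\ge c_1L|E|,\tag{2.5}$$

where $c_0,c_1>0$ depend only on $d$.

*Step 3. A single metric.* On a great circle take points $x_k$, $k\ge0$, at distance $2^{-k}$ from a fixed point and on the same side of it. Let $D_k$ be the ball about $x_k$ of radius $2^{-k-7}$. For $k\ge1$ carry out Steps 1 and 2 in $D_k$, with $L=k$ and with $e_2$ tangent to the great circle. This gives functions $\psi_k$. Set

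$$g=\exp\Big(2\sum_{k\ge1}\varepsilon_k\psi_k\Big)g_0 .$$

If the $\varepsilon_k$ are small enough, $g$ is smooth and lies in any prescribed $C^\infty$ neighborhood of $g_0$.

A great circle through $x_k$ whose direction has $v_1\ge1/2$ stays at distance at least $\operatorname{dist}(x_k,x_l)/5\ge2^{-k}/10$ from every $D_l$ with $l\ne k$. For small $\varepsilon_k$, the geodesics used at stage $k$ therefore miss the other balls and are geodesics of $g$. So (2.5) holds for $g$ with every $L=k$, and this excludes restricted weak type $(p,p)$ for all $p<\infty$.

None of these geodesics meets $D_0$. Since $S^d\setminus D_0$ is a disc, it embeds in any closed $d$-manifold, and $g$ extends from it to a smooth metric on that manifold. $\square$

## 3. Estimates in higher dimensions

In this section the metric need only be smooth. We allow $d=2$ except in the proof of Proposition 3.2. For $F$ on $SM$ and $a\in C_0^\infty(\mathbb R\times SM)$ put

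$$R^aF(t,x)=\int_{S_xM}a(t,x,v)F(\Phi_t(x,v))\,d\sigma_x(v).$$

We write $R$ for the same operator with $a=1$. Thus $A_tf=R(f\circ\pi)(t,\cdot)$ and $\partial_tRF=R(XF)$.

If $\mathcal D$ is a first order differential operator on $\mathbb R\times SM$ with $C_0^\infty$ coefficients, then

$$\int_{S_xM}\mathcal D(F\circ\Phi_t)\,d\sigma_x=\sum_iD_iR^{a_i}F,\tag{3.1}$$

a finite sum in which the $D_i$ are differential operators of order at most one on $\mathbb R\times M$. To see this, work in local orthonormal frames and integrate by parts in $v$. In particular, $R^a(ZF)$ has this form for every smooth vector field $Z$ on $SM$.

Let $P=\sqrt{-\Delta}$ and $\langle\tau\rangle=1+|\tau|$. Define

$$W(\tau,\mu)=\big(|\mu^2-\tau^2|+\langle\tau\rangle^\kappa\big)^{1/4},\qquad \kappa=\begin{cases}2,&d\ge3,\\1,&d=2,\end{cases}$$

and write $W$ also for the operator $W(D_t,P)$. The following is a Riemannian form of the averaging lemmas in [8] and [4].

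**Proposition 3.1.** $\|WR^aF\|_{L^2(\mathbb R\times M)}\lesssim\|F\|_{L^2(SM)}$.

**Proof.** We have $W(\tau+\sigma,\mu)\lesssim\langle\sigma\rangle W(\tau,\mu)$. Use a partition of unity in $t$, expand $a(t,\Phi_{-t}z)$ in a Fourier series in $t$, and absorb the rapidly decreasing coefficients into $F$. This reduces matters to the case where $a=a(t)$ is supported in a short interval.

If $G$ is supported over that interval, the invariance of $dz$ gives

$$\Big\|\int G(t,\pi\Phi_{-t}z)\,dt\Big\|^2_{L^2(dz)}=\iint\chi(t-t')\langle G(t),A_{t-t'}G(t')\rangle\,dt\,dt'.$$

Here $\chi$ is even, equals one near $0$, and is supported well within the injectivity radius. Only small radii appear, wherever the interval lies. By duality and Plancherel's theorem it suffices to bound $W(\tau,P)K(\tau)W(\tau,P)$ on $L^2(M)$ uniformly in $\tau$, where

$$K(\tau)=\int\chi(s)A_se^{-i\tau s}\,ds .$$

The operator $K(\tau)$ is self-adjoint. With $\rho=\operatorname{dist}(x,y)$, its kernel is

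$$\frac{2\chi(\rho)\cos\tau\rho}{|S^{d-1}|\,\rho^{d-1}\,\Theta(x,y)},$$

where $\Theta=1+O(\rho^2)$ is the volume density in normal coordinates. Split $K=\sum K_r$ smoothly into dyadic pieces with $\rho\approx r$. The mixed Hessian of $\rho$ has rank $d-1$. Rescaling and Hörmander's $L^2$ estimate for oscillatory integrals [12] give

$$\|K_r\|\lesssim r(1+|\tau|r)^{-(d-1)/2}\le s_r,\qquad s_r:=r(1+|\tau|r)^{-1/2}.\tag{3.2}$$

Since $|\nabla_y\rho|=1$, applying $\Delta_y+\tau^2$ produces kernels with the same phases and with amplitudes larger by a factor $O(|\tau|r^{-1}+r^{-2})=O(s_r^{-2})$. Hence

$$\|K_r(P^2-\tau^2)\|\lesssim s_r^{-1}.\tag{3.3}$$

We claim that

$$\|K(\tau)\|\lesssim\langle\tau\rangle^{-\kappa/2}.\tag{3.4}$$

For $d\ne3$ this follows by summing (3.2). For $d=3$ we use Hadamard's construction [7]. For small $s>0$ the kernel of $P^{-1}\sin sP$ is

$$\frac{\delta_0(s-\rho)}{4\pi\rho\,\Theta^{1/2}}+\mathbf 1_{\{\rho<s\}}V(s,x,y),$$

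where $\delta_0$ is the Dirac mass and $V$ is smooth. Compare $K(\tau)$ with

$$\int\chi(s)\frac{\sin sP}{sP}e^{-i\tau s}ds=\frac12\int_{-1}^1\widehat\chi(\tau-uP)\,du,$$

which has norm $O(\langle\tau\rangle^{-1})$ by the spectral theorem. The kernel of the difference is

$$\frac{\chi(\rho)\cos\tau\rho}{2\pi\rho^2}\big(\Theta^{-1}-\Theta^{-1/2}\big)-2\int_\rho^\infty\chi(s)V(s,x,y)\cos\tau s\,\frac{ds}s .$$

The dyadic pieces of the first term satisfy (3.2) with an extra factor $r^2$. The second term is $O(\langle\tau\rangle^{-1}\rho^{-1})$ after an integration by parts, so Schur's test applies to it. This proves (3.4).

Let $L_j=2^j\langle\tau\rangle^\kappa$. For $j\ge1$ let $\Pi_j$ be the spectral projection to $L_j\le|P^2-\tau^2|<L_{j+1}$, and let $\Pi_0$ be the projection to $|P^2-\tau^2|<L_1$. The numbers $s_r$ increase geometrically with $r$. So for $j\ge1$, (3.2) and (3.3) give

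$$\|K\Pi_j\|\lesssim\sum_r\min\{s_r,(s_rL_j)^{-1}\}\lesssim L_j^{-1/2}.$$

For $j=0$ the same bound is (3.4). By self-adjointness, $\|\Pi_iWKW\Pi_j\|\lesssim2^{-|i-j|/4}$, and we may sum. $\square$

We next decompose in frequency and in angle. Fix a coordinate patch and a cutoff $\zeta$ supported in it. Over the patch use coordinates $(y,\omega)$ on $SM$, where $\omega\in S^{d-1}$ is the Euclidean direction of the covector dual to $v$. Write $\eta_\omega=\eta-(\eta\cdot\omega)\omega$.

Let $\vartheta\in C_0^\infty(\mathbb R^d)$ be radial, equal to one for $|\eta|\le1$ and to zero for $|\eta|\ge2$. Set $S_k=\vartheta(2^{-k}D)$, $Q_0=S_0$, and $Q_k=S_k-S_{k-1}$ for $k\ge1$. Let $q_k$ be the multiplier of $Q_k$.

Fix $k\ge1$, and put $\lambda=2^k$ and $\theta_0=2^{-\lfloor k/2\rfloor}$. For dyadic $\theta\in[\theta_0,1]$ define

$$m_\theta(\eta,\omega)=\begin{cases}q_k(\eta)\big[\vartheta\big(\tfrac{\eta_\omega}{2\theta\lambda}\big)-\vartheta\big(\tfrac{\eta_\omega}{\theta\lambda}\big)\big],&\theta>\theta_0,\\[2pt] q_k(\eta)\,\vartheta\big(\tfrac{\eta_\omega}{2\theta_0\lambda}\big),&\theta=\theta_0.\end{cases}$$

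For $f$ on $\mathbb R^d$ let $F_\theta(y,\omega)=\zeta(y)\,m_\theta(D,\omega)f(y)$. Then

$$A_t(\zeta Q_kf)(x)=\sum_\theta RF_\theta(t,x).\tag{3.5}$$

**Proposition 3.2.** *Let $d\ge2$ and $2<p<\infty$. Then $\|RF_\theta\|_{p,*}\lesssim\theta^\epsilon\|f\|_p$, uniformly in $k$.*

Say that $F$ is *of type $\theta$* if it is a sum of boundedly many terms $a(y,\omega)\,m(D,\omega)f(y)$ with the following properties.

- The coefficient $a$ is supported over $\operatorname{supp}\zeta$ and has uniformly bounded derivatives.
- The multiplier $m$ is supported in $\operatorname{supp}m_\theta$.
- Each $\theta^{|\alpha|}\partial_\omega^\alpha m(\cdot,\omega)$ is a bump function uniformly adapted to the box $|\eta\cdot\omega|\lesssim\lambda$, $|\eta_\omega|\lesssim\theta\lambda$.

The function $F_\theta$ is of type $\theta$. The multipliers in question have uniformly integrable kernels and satisfy $\int|m(\eta,\omega)|^2d\omega\lesssim\theta^{d-1}$. By interpolation, every $F$ of type $\theta$ satisfies

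$$\|F\|_p\lesssim\theta^{(d-1)/p}\|f\|_p,\qquad2\le p\le\infty.\tag{3.6}$$

If $F$ is of type $\theta$, then so are $\theta\,\partial_\omega F$ and $\lambda^{-1}XF$. We shall combine this with the Sobolev inequality in $t$,

$$\|RF\|_{p,*}\lesssim\lambda^{1/p}\big(\|R^aF\|_p+\|R^a(\lambda^{-1}XF)\|_p\big),\tag{3.7}$$

where $a=a(t)$ equals one on $[0,T]$.

**Lemma 3.3.** *Let $2\le p<\infty$ and $0<s<1$. Suppose that every $R^a$ maps $L^p(SM)$ to $L^p_s(\mathbb R\times M)$. Then for $F$ of type $\theta$*

$$\|R^aF\|_p\lesssim\lambda^{-s}\theta^{(d-1)/p}\|f\|_p .$$

**Proof.** Since $|\eta|\approx\lambda$, we can write $F=\lambda^{-1}(G_0+\sum_i\partial_{y_i}G_i)$ with all $G_i$ of type $\theta$. By (3.1) and (3.6), $u=R^aF$ satisfies

$$\|u\|_{L^p_s}+\lambda\|u\|_{L^p_{s-1}}\lesssim\theta^{(d-1)/p}\|f\|_p .$$

Now use $\|u\|_p\lesssim\|u\|_{L^p_s}^{1-s}\|u\|_{L^p_{s-1}}^s$. $\square$

**Proof of Proposition 3.2 for $d\ge3$.** Here $W\approx(1+|\tau|+\mu)^{1/2}$, so Lemma 3.3 applies with $p=2$ and $s=1/2$. By (3.7),

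$$\|RF_\theta\|_{2,*}\lesssim\theta^{(d-1)/2}\|f\|_2.$$

Interpolate with the bound $\|RF_\theta\|_{\infty,*}\lesssim\|f\|_\infty$. $\square$

## 4. Estimates in higher dimensions, cont.

We now assume that the metric is analytic and deduce Theorem 1.1 from Proposition 3.2. The argument is valid for all $d\ge2$. The first step shows that frequencies which are not normal to the geodesic sphere contribute little once $\lambda$ exceeds $1/\beta$.

**Lemma 4.1.** *If $0\le t\le T$ and $\beta=\beta(t,x)$, then*

$$|RF_\theta(t,x)|\lesssim(1+\theta^2\lambda\beta)^{-c}\|f\|_\infty .$$

**Proof.** Let $\|f\|_\infty=1$. We may assume that $\theta^2\lambda\beta$ is large. Since $\beta\lesssim1$, this forces $\theta>\theta_0$, and so $|\eta_\omega|\approx\theta\lambda$ on the support of $m_\theta$. Let $Y_i=(e_i)_\omega\cdot\partial_y$. Since $\sum_i((e_i)_\omega\cdot\eta)^2=|\eta_\omega|^2$, we may write

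$$F_\theta=(\theta\lambda)^{-1}\Big(H_0+\sum_{i=1}^dY_iH_i\Big)$$

with all $H_i$ of type $\theta$. In particular $|H_i|\lesssim1$ and $|\partial_\omega H_i|\lesssim\theta^{-1}$.

Fix $(t,x)$. For those $v$ whose geodesic is in the patch at time $t$, write $\Psi(v)=\Phi_t(x,v)=(y(v),\omega(v))$. The vector $(e_i)_{\omega(v)}$ is orthogonal to the geodesic in the Riemannian metric. Let $E_i(v)\in v^\perp$ be its parallel transport back to $x$. Over $\operatorname{supp}\zeta$, both $E_i$ and $\omega$ have bounded derivatives in $v$.

Where $J\ne0$, define a vector field on $S_xM$ by

$$Z_i=B^{-1}E_i=J^{-1}B^\sharp E_i .$$

By the definition of $B$ we have $Z_iy=(e_i)_\omega$. Hence

$$(Y_iH_i)\circ\Psi=Z_i(H_i\circ\Psi)-(Z_i\omega)\cdot(\partial_\omega H_i)\circ\Psi .\tag{4.1}$$

Let $\chi_\varepsilon(v)$ be a fixed smooth function of $J/(\varepsilon\|J\|_\infty)$ which vanishes for $|J|\le\varepsilon\|J\|_\infty$ and equals one for $|J|\ge2\varepsilon\|J\|_\infty$. On its support, (2.2) gives

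$$|\nabla\chi_\varepsilon|\lesssim\varepsilon^{-1},\qquad|Z_i|\lesssim(\varepsilon\beta)^{-1},\qquad|\operatorname{div}Z_i|\lesssim\varepsilon^{-2}\beta^{-1}.$$

Insert (4.1) and integrate its first term by parts. We obtain

$$\Big|\int\chi_\varepsilon\,F_\theta\circ\Psi\,d\sigma_x\Big|\lesssim\frac1{\theta\lambda}\Big(1+\frac1{\varepsilon^2\beta}+\frac1{\varepsilon\beta\theta}\Big)\lesssim\frac1{\varepsilon^2\theta^2\lambda\beta}.$$

By (2.2), the contribution of $1-\chi_\varepsilon$ is $O(\varepsilon^c)$. Choose $\varepsilon=(\theta^2\lambda\beta)^{-1/3}$. $\square$

**Proposition 4.2.** *For $2<p<\infty$, $k\ge1$ and $N\ge1$,*

$$\|A_t(\zeta Q_kf)\|_{p,*}\lesssim\|f\|_p,\tag{4.2}$$

$$\|\mathbf 1_{\{2^k\beta\ge N\}}A_t(\zeta Q_kf)\|_{p,*}\lesssim N^{-\epsilon}\|f\|_p .\tag{4.3}$$

**Proof.** The first bound follows from (3.5) and Proposition 3.2.

For the second, interpolate Lemma 4.1 with Proposition 3.2, the latter taken at an exponent between $2$ and $p$. This gives

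$$\|\mathbf 1_{\{2^k\beta\ge N\}}RF_\theta\|_{p,*}\lesssim\theta^\epsilon(1+\theta^2N)^{-\epsilon}\|f\|_p .$$

Sum separately over $\theta\le N^{-1/4}$ and $\theta>N^{-1/4}$. $\square$

**Proof of Theorem 1.1.** Let $2<p<\infty$. By a partition of unity we may assume that $f$ is smooth and that $\zeta=1$ on its support. Split $A_t(\zeta Q_kf)=N_kf+U_kf$, where

$$N_kf(t,x)=\int_{\{\delta(x,v,t)\le2^{-k}T\}}(\zeta Q_kf)(\gamma_{x,v}(t))\,d\sigma_x(v).$$

Since $0\in\mathcal C(z)$, we have $\delta\le T$ for $0\le t\le T$, and thus $U_0=0$. Hence

$$A_tf=\sum_{k\ge0}N_kf+\sum_{k\ge1}U_kf.$$

To estimate the first sum, define on $M$ the nontangential maximal function

$$f^*(y')=\sup\{|\zeta S_kf(y)|:\ k\ge0,\ \operatorname{dist}(y,y')<2^{1-k}T\}.$$

It is lower semicontinuous. By the Hardy–Littlewood theorem, $\|f^*\|_p\lesssim\|f\|_p$ for every $f\in L^p(\mathbb R^d)$.

For fixed $(x,v,t)$, the integrands in $\sum_kN_kf$ telescope to $\zeta S_jf(\gamma_{x,v}(t))$, where $j$ is the largest integer with $\delta\le2^{-j}T$. If $\delta=0$, they sum to $f(\gamma_{x,v}(t))$. A point $t'$ of $\mathcal C(x,v)$ nearest to $t$ lies in $[0,2T]$, and in both cases the sum is at most $f^*(\gamma_{x,v}(t'))$ in absolute value. Each single integrand is at most twice this. Therefore

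$$\Big|\sum_kN_kf(t,x)\Big|+\sup_k|N_kf(t,x)|\le3\,\mathcal Nf^*(x).\tag{4.4}$$

By Lemma 2.2, the first sum satisfies the required estimate.

For the second sum, let $\Omega_l=\{(t,x):2^{-l}\le\beta(t,x)<2^{1-l}\}$ for $l\in\mathbb Z$. Outside these sets $\delta(x,v,t)=0$ for all $v$, so every $U_kf$ vanishes there. We claim that

$$\|\mathbf 1_{\Omega_l}U_kf\|_{p,*}\lesssim2^{-\epsilon|k-l|}\|f\|_p,\qquad f\in L^p(\mathbb R^d).\tag{4.5}$$

By (4.2) and (4.4), the operators $N_k$ and $U_k$ are bounded uniformly in $k$ at every exponent greater than $2$. Corollary 2.4 gives, on $\Omega_l$,

$$|U_kf|\lesssim2^{-c(l-k)}\|f\|_\infty\quad\text{if }k\le l,\qquad|N_kf|\lesssim2^{-c(k-l)}\|f\|_\infty\quad\text{if }k>l.$$

For $k\le l$, (4.5) follows by interpolation. For $k>l$, interpolation gives the corresponding bound for $N_k$, and we combine it with (4.3).

Let $\widetilde Q_k=Q_{k-1}+Q_k+Q_{k+1}$, so that $U_k=U_k\widetilde Q_k$. The sets $\Omega_l$ are disjoint. Hence

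$$\begin{aligned}\Big\|\sum_kU_kf\Big\|_{p,*}&\le\sum_{m\in\mathbb Z}\Big(\sum_k\|\mathbf 1_{\Omega_{k+m}}U_kf\|_{p,*}^p\Big)^{1/p}\\&\lesssim\sum_m2^{-\epsilon|m|}\Big(\sum_k\|\widetilde Q_kf\|_p^p\Big)^{1/p}\lesssim\|f\|_p ,\end{aligned}$$

where the last step uses $p\ge2$. $\square$

## 5. Estimates in two dimensions

It remains to prove Proposition 3.2 for $d=2$. We prove an $L^2$ bound with no gain in $\theta$ and an $L^6$ bound with a gain. The metric need only be smooth.

Locally on $SM$, let $V$ generate the rotation of the fibers, and let $X_\perp$ be the horizontal lift of $v^\perp$. These two fields span the kernel of the contact form $\alpha=\langle v,dx\rangle$. The flow preserves $\alpha$.

**Proposition 5.1.** *If $d=2$ then $\|RF_\theta\|_{2,*}\lesssim\|f\|_2$.*

**Proof.** By (3.7) it suffices to show, for $F$ of type $\theta$, that

$$\|R^aF\|_2\lesssim\lambda^{-1/2}\|f\|_2.\tag{5.1}$$

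Since $W^4\gtrsim1+|\tau|+\mu$, Proposition 3.1 shows that $R^a$ maps $L^2$ to $L^2_{1/4}$. For $\theta=\theta_0\approx\lambda^{-1/2}$, (5.1) now follows from Lemma 3.3. We also see that every expression $u$ of the form (3.1), with $H$ in place of $F$, satisfies

$$\|W^{-3}u\|_2\lesssim\|u\|_{L^2_{-3/4}}\lesssim\|H\|_2 .\tag{5.2}$$

Let $\theta>\theta_0$, and put $Y=\omega^\perp\cdot\partial_y$. Since $|\eta_\omega|\approx\theta\lambda$, we can write

$$F=(\theta\lambda)^{-2}(Y^2H_2+YH_1+H_0)\tag{5.3}$$

with all $H_i$ of type $\theta$. The field $Y$ lies in $\ker\alpha$, so its pullback by $\Phi_t$ has the form $c_1X_\perp+c_2V$ with smooth coefficients.

Let $u=H_2\circ\Phi_t$. We compute locally, and write $\equiv$ for equality modulo expressions of the form (3.1) in $H_2$. In a second order term containing $V$, we may commute $V$ to the left and integrate by parts. Such terms are therefore $\equiv0$.

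In a local orthonormal frame, $X^2+X_\perp^2$ differs from $\Delta_x$ only by terms of this kind and by terms of lower order. Moreover $X^2u=\partial_t^2u$. Hence

$$R^a(Y^2H_2)\equiv\int ac_1^2\,X_\perp^2u\,d\sigma_x\equiv\int ac_1^2\,(\Delta_x-\partial_t^2)u\,d\sigma_x\equiv(\Delta-\partial_t^2)R^{ac_1^2}H_2 .$$

Since $|\mu^2-\tau^2|\le W^4$, Proposition 3.1 and (5.2) give $\|W^{-3}R^a(Y^2H_2)\|_2\lesssim\|H_2\|_2$. The other two terms in (5.3) are covered by (5.2).

Using (3.6) and Proposition 3.1 once more, we obtain

$$\|W^{-3}R^aF\|_2\lesssim(\theta\lambda)^{-2}\theta^{1/2}\|f\|_2,\qquad\|WR^aF\|_2\lesssim\theta^{1/2}\|f\|_2 .$$

Now (5.1) follows from

$$\|R^aF\|_2\le\|WR^aF\|_2^{3/4}\,\|W^{-3}R^aF\|_2^{1/4}.\qquad\square$$

For the $L^6$ bound we use the following result of Bentsen [2], which builds on the work of Pramanik and Seeger [10].

**Theorem 5.2** ([2]). *Let $\Omega_L,\Omega_R$ be three-dimensional manifolds. Let $\mathcal I\subset\Omega_L\times\Omega_R$ be a four-dimensional submanifold which projects submersively to both factors, and let $\mathcal R$ be an associated Radon transform with smooth compactly supported density. Suppose that*

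*(a) the projection of $N^*\mathcal I\setminus0$ to $T^*\Omega_L$ has only Whitney folds as singularities;*

*(b) its projection to $T^*\Omega_R$ has only blowdowns as singularities;*

*(c) the singular set projects submersively to $\Omega_L$.*

*Then $\mathcal R$ maps $L^p(\Omega_R)$ to $L^p_{1/p}(\Omega_L)$ for $4<p<\infty$.*

At a fold or a blowdown the rank drops by one and the Jacobian vanishes simply. The kernel of the differential is transversal to the singular hypersurface at a fold, and everywhere tangent to it at a blowdown.

**Proposition 5.3.** *If $d=2$ then $\|RF_\theta\|_{6,*}\lesssim\theta^{1/6}\|f\|_6$.*

**Proof.** We apply Theorem 5.2 to $R^a$, with $\Omega_L=\mathbb R\times M$, $\Omega_R=SM$ and

$$\mathcal I=\{(t,x,z):\pi\Phi_{-t}z=x\}.$$

Both projections of $\mathcal I$ are submersions. The conormal bundle is parametrized by $(t,x,v,\xi)$, where $z=\Phi_t(x,v)$ and $\xi\in T_x^*M\setminus0$.

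The left projection is

$$(t,x,v,\xi)\mapsto(t,x,\xi(v),\xi).$$

The function $v\mapsto\xi(v)$ on the circle has nondegenerate critical points, located where $\xi(v^\perp)=0$. This proves (a) and (c).

For the right projection, use the parameters $z$, $t$, $\xi_1=\xi(v)$ and $\xi_2=\xi(v^\perp)$. Let $\alpha_\perp=\langle v^\perp,dx\rangle$. Up to sign, the projection is

$$(z,t,\xi_1,\xi_2)\mapsto\big(z,\ \xi_1\alpha(z)+\xi_2e(t,z)\big),\qquad e(t,\cdot)=\Phi_{-t}^*\alpha_\perp .$$

By the structure equations, the Lie derivative of $\alpha_\perp$ along $X$ is, up to sign, the connection form. Thus $\alpha$, $e$ and $\partial_te$ are linearly independent. The Jacobian is therefore a nonzero multiple of $\xi_2$. On $\{\xi_2=0\}$ the kernel is spanned by $\partial_t$, which is tangent to that hypersurface. This proves (b).

Hence $R^a$ maps $L^6$ to $L^6_{1/6}$, and the assertion follows from Lemma 3.3 and (3.7). $\square$

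Interpolating Propositions 5.1 and 5.3 and the $L^\infty$ bound gives Proposition 3.2 for $d=2$. By §4, this completes the proof of Theorem 1.1.
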